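\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Se{\mathcal S}
\newcommand\Oo{\mathcal O}
\newcommand\Hh{\mathcal H}
\newcommand\vv{\vee\vee}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\QM}{QM}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[CLOSEDNESS AND STABILITY OF PREORDERINGS]{CLOSEDNESS AND STABILITY OF PREORDERINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}

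\begin{abstract}
Netzer proved that if a semi-algebraic set contains enough tentacles, then all finitely generated quadratic modules describing it are stable and closed. We allow the tentacles to be curved, and show that in dimension at least three the condition then becomes necessary as well. It already follows from the closedness of a single finitely generated preordering describing the set.

Such a preordering is therefore closed if and only if it is stable, and the degree bound is then linear. This holds for Zariski-dense sets in any irreducible affine variety of dimension at least three, without regularity assumptions. It fails in dimension two.
\end{abstract}
\maketitle

\section{Introduction}
Polynomials $f_1,\ldots,f_s\in\R[\underline X]=\R[X_1,\ldots,X_n]$ define a basic closed semi-algebraic set
$$S=\Se(f_1,\ldots,f_s)=\{x\in\R^n\mid f_1(x)\geq0,\ldots,f_s(x)\geq0\}.$$
They also define two cones of polynomials that are nonnegative on $S$. One is the quadratic module
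$$\QM(f_1,\ldots,f_s)=\Big\{\sigma_0+\sigma_1f_1+\cdots+\sigma_sf_s\mid\sigma_i\in\sum\R[\underline X]^2\Big\}.$$
The other is the preordering $\PO(f_1,\ldots,f_s)$, the quadratic module generated by all products of the $f_i$. Such a cone is \emph{closed} if membership in it can be tested with linear functionals. It is \emph{stable} if its elements have representations in which the degrees of the $\sigma_i$ are bounded in terms of the degree of the element.

Powers and Scheiderer \cite{PoS} showed that stability implies closedness when $S$ has interior points. Netzer \cite[Theorem 5.4]{N} gave a geometric condition for both properties. Suppose that $S$ contains \emph{standard tentacles}
$$T_{K,z}=\{(\lambda^{z_1}\xi_1,\ldots,\lambda^{z_n}\xi_n)\mid\lambda\geq1,\ \xi\in K\},$$
each with a compact base $K$ with nonempty interior, in directions $z^{(1)},\ldots,z^{(m)}\in\Z^n$. If
\begin{equation}\label{netzer}
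r_1z^{(1)}+\cdots+r_mz^{(m)}\succ0\quad\text{for some }r_j\in\N,
\end{equation}
meaning that all entries are positive, then every finitely generated quadratic module describing $S$ is stable and closed. He also showed that \eqref{netzer} holds exactly if no nonconstant polynomial is bounded on the union of these tentacles. Plaumann and Scheiderer \cite{PlS2} obtained degree bounds for sets with a compatible toric completion. Mondal and Netzer \cite{MN} studied curved tentacles in the plane, and found that the absence of bounded polynomials does not in general limit the degrees of polynomials of given growth.

Less was known in the converse direction. If $\dim S\geq3$, a finitely generated preordering never contains all nonnegative polynomials \cite{S1}. So it is not closed if it has the Strong Moment Property, for example if $S$ is compact \cite{Sch1}. This argument says nothing when the Strong Moment Property fails, as it does for a slab in $\R^3$. The other general tool for computing closures, the fibre theorem \cite{Sch2,CMN}, requires nonconstant bounded polynomials.

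We prove a converse of Netzer's theorem for all $n\geq3$. We admit tentacles $\tau$ that are swept out by analytic families of curves, and write $\deg_\tau f$ for the order of growth of $f$ along $\tau$ (Section \ref{sec:wide}). For $S$ with nonempty interior, Theorem \ref{main} says that the following are equivalent:
\begin{itemize}
\item $S$ contains tentacles $\tau_1,\ldots,\tau_m$ with $r_1\deg_{\tau_1}+\cdots+r_m\deg_{\tau_m}\geq\deg$ for some $r_j\in\N$;
\item \emph{every} finitely generated quadratic module describing $S$ is stable, with a linear degree bound, and closed;
\item \emph{some} finitely generated preordering describing $S$ is closed.
\end{itemize}
The new point is that closedness alone produces the tentacles, and with them the degree bound. In particular, closedness of a finitely generated preordering depends only on $S$. The theorem is proved on arbitrary irreducible affine varieties, so it also applies to sets without interior (Corollary \ref{reducible}). The restriction $n\geq3$ is necessary (Section \ref{sec:ex}).

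The tentacles are found on a completion adapted to $S$, in the spirit of \cite{PoS,PlS1} (Section \ref{sec:compl}). If there are too few of them, a dimension count of Siegel--Andreotti type \cite{An} singles out a complex point $b$. Skoda's division theorem then gives an approximate B\'ezout identity at $b$ with bounded coefficients (Section \ref{sec:div}). Identities of this shape are familiar from Waelbroeck's spectral theory, see \cite{F}. In Section \ref{sec:char} we use the identity to construct an element of the closure that lies outside of the preordering. The obstruction that keeps it outside, the difference between the square and the symbolic square of the ideal of a curve, is due to Benoist \cite{B}, who used it to construct bad points of nonnegative polynomials.

\section{Notations and Preliminaries}
Let $A=\R[X_1,\ldots,X_N]/\mathfrak p$ be a domain of dimension $n\geq1$ and $V=\Spec A\subseteq\mathbb A^N$. The main case is $A=\R[X_1,\ldots,X_n]$. For $0\neq f\in A$, let $\deg f$ be the least degree of a polynomial representing $f$. We write $A_\C=A\otimes_\R\C$, and $f\mapsto f^*$ for the conjugation of coefficients. So $ff^*$ is a sum of two squares in $A$. The Euclidean norm of a tuple is denoted by $|\cdot|$.

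Generators of a quadratic module $M\subseteq A$ are taken to be nonzero. We say that $M$ \emph{describes} the set $\Se(M)\subseteq V(\R)$ on which all its elements are nonnegative. The ideal $\supp(M)=M\cap-M$ is zero if $\Se(M)$ is Zariski-dense in $V$. Let $M^\vee$ be the set of linear functionals $L\colon A\to\R$ with $L\geq0$ on $M$. The \emph{closure} of $M$ is
$$M^{\vv}=\{f\in A\mid L(f)\geq0\text{ for all }L\in M^\vee\},$$
and $M$ is \emph{closed} if $M=M^{\vv}$. If $L\in M^\vee$ and $\phi\in A$, then $L(\phi^2\,\cdot\,)\in M^\vee$. We extend $L$ to a $\C$-linear functional on $A_\C$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|L(fg)|\leq L(ff^*)^{1/2}L(gg^*)^{1/2}\leq L(ff^*)+L(gg^*).
\end{equation}

The module $M=\QM(f_1,\ldots,f_s)$ is \emph{stable} if for each $d$ there is some $d'$ such that all elements of $M$ of degree at most $d$ can be represented using squares of elements of degree at most $d'$. It has the \emph{Strong Moment Property} if $M^{\vv}$ contains all $f$ with $f\geq0$ on $\Se(M)$.

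\begin{theorem}[Powers, Scheiderer \cite{PoS,S2}; see also \cite{M1}]\label{scheid}
If $M$ is finitely generated and stable, then $M^{\vv}=M+\sqrt{\supp(M)}$. If in addition $\dim\Se(M)\geq2$, then $M$ does not have the Strong Moment Property.
\end{theorem}

The next lemma is the only point in the proof of the main theorem where products of generators are needed.

\begin{lemma}\label{denom}
Let $P$ be a finitely generated preordering with $\Se(P)$ Zariski-dense. If $f\geq0$ on $\Se(P)$, then $p^2f\in P$ for some $0\neq p\in A$.
\end{lemma}
\begin{proof}
Let $f\neq0$. The Positivstellensatz gives $pf=f^{2l}+p'$ with $p,p'\in P$. The right side is nonzero by density, so $p\neq0$, and $p^2f=p(f^{2l}+p')\in P$.
\end{proof}

We need the following case of Skoda's division theorem (exponent $\alpha=1+1/n$). For the formulation on domains spread over $\C^n$, see \cite{Si}.

\begin{theorem}[Skoda \cite{Sk}]\label{skoda}
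Let $Y$ be a Stein manifold with a local biholomorphism $t\colon Y\to\C^n$, and let $dt$ be the pullback of Lebesgue measure. Let $\varphi$ be plurisubharmonic on $Y$, and let $g=(g_1,\ldots,g_\mu)$, $\mu>n$, be holomorphic functions without common zero. If $f$ is holomorphic and
$$J=\int_Y|f|^2|g|^{-2(n+2)}e^{-\varphi}\,dt<\infty,$$
then $f=\sum_ig_i\eta_i$ with holomorphic functions $\eta_i$ such that
$$\int_Y|\eta_i|^2|g|^{-2(n+1)}e^{-\varphi}\,dt\leq(n+1)J.$$
\end{theorem}

\section{Definition of Tentacles and Wide Sets}\label{sec:wide}

\begin{definition}
Let $S\subseteq V(\R)$, and let $K$ be a closed ball in some $\R^l$. A map $\tau\colon[1,\infty)\times K\to S$ is a \emph{tentacle in $S$} if its image is Zariski-dense in $V$ and, for some $d\in\N$, the map $(\sigma,\xi)\mapsto\sigma^d\tau(1/\sigma,\xi)\in\R^N$ extends real analytically to a neighbourhood of $[0,1]\times K$.
\end{definition}

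For $0\neq f\in A$ there is then a unique integer $\deg_\tau f$ such that
$$f(\tau(\lambda,\xi))=\lambda^{\deg_\tau f}\big(F(\xi)+O(1/\lambda)\big)$$
with an analytic function $F\not\equiv0$ on $K$. We have $\deg_\tau(fg)=\deg_\tau f+\deg_\tau g$ and $\deg_\tau f\leq d\cdot\deg f$. If $|g|\leq|f|$ on $S$, then $\deg_\tau g\leq\deg_\tau f$. To see this, take $\xi$ such that neither leading coefficient vanishes.

\begin{definition}
$S$ is \emph{wide} if there are tentacles $\tau_1,\ldots,\tau_m$ in $S$, $m\geq1$, and a constant $c>0$ with
\begin{equation}\label{wide}
\deg f\leq c\cdot\max_j\deg_{\tau_j}f\qquad\text{for all }0\neq f\in A.
\end{equation}
\end{definition}

Only constants are bounded on a wide set. A standard tentacle $T_{K,z}$ contains a tentacle for which $\deg_\tau$ is the weighted degree with weights $z$. Applying \eqref{netzer} to the exponents of $f$, we see that all sets covered by Netzer's theorem are wide. His argument for stability carries over.

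\begin{proposition}\label{suff}
Let $S$ be wide and $0\neq\gamma\in A$. There is a constant $c'$ such that $\deg g\leq c'(1+\deg f)$ whenever $g\neq0$ and $0\leq\gamma g^2\leq f$ on $S$. Hence every finitely generated quadratic module describing $S$ is stable, with a linear degree bound, and closed.
\end{proposition}
\begin{proof}
For each $j$ we have $2\deg_{\tau_j}g\leq d_j\deg f-\deg_{\tau_j}\gamma$, with $d_j$ depending only on $\tau_j$. Now use \eqref{wide}. The bound applies to each term in a representation of $f$, where $\gamma$ is $1$ or a generator. Closedness follows from Theorem \ref{scheid}, since $S$ is Zariski-dense.
\end{proof}

\section{Tentacles from a Completion}\label{sec:compl}
From now on let $P=\PO(f_1,\ldots,f_s)$ describe a Zariski-dense set $S\subseteq V(\R)$.

Choose a Noether normalization $\R[t]=\R[t_1,\ldots,t_n]\subseteq A$. Choose $0\neq h\in\R[t]$ such that $B=A[1/h]$ is finite \'etale over $\R[t,1/h]$ and all $f_i$ are units of $B$. Let $x=(x_1,\ldots,x_\ell)$ be generators of $B$ that include $t_1,\ldots,t_n$ and $1/h$. They embed $Y=\Spec B$ in $\mathbb A^\ell$. So $Y(\C)$ is a closed submanifold of $\C^\ell$, and $t$ makes it a covering space of $\C^n\setminus\{h=0\}$. The set $S\cap Y(\R)$ is nonempty, and it is open and closed in $Y(\R)$. In particular $Y$ is geometrically irreducible.

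Let $\overline V$ and $\overline Y$ be the projective closures. Apply Hironaka's theorem to the closure of $Y$ in $\overline V\times\overline Y$. By blowing up outside of $Y$, we obtain a smooth projective $\R$-variety $W\supseteq Y$ whose boundary $W\setminus Y$ is a divisor with simple normal crossings. Let $\pi\colon W\to\overline V$ be the projection; note that $\pi^{-1}(Y)=Y$. Let $H$ and $H'$ be the pullbacks of the hyperplanes at infinity of $\overline V$ and $\overline Y$. The support of $H'$ is the whole boundary. Since $H+H'$ is ample before blowing up, some divisor supported on the boundary is ample on $W$.

Let $\widehat S$ be the closure of $S\cap Y(\R)$ in $W(\R)$. Let $E_1,\ldots,E_m$ be the irreducible components of $H$ that meet $\widehat S$. Let $Z$ be the sum of the other components of $H$, and put $U=W\setminus Z$.

\begin{lemma}\label{tent}
For each $j$ there is a tentacle $\tau_j$ in $S$ with $\deg_{\tau_j}=-\ord_{E_j}$.
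\end{lemma}
\begin{proof}
At a point of $E_j\cap\widehat S$, take regular parameters $w_1,\ldots,w_n$ such that locally $E_j=\{w_1=0\}$ and the boundary is $\{w_1\cdots w_l=0\}$. After rescaling, they identify a small neighbourhood in $W(\R)$ with $(-2,2)^n$. The set $S$ contains a connected component of the complement of the boundary in this cube. After sign changes it thus contains $(0,2)^n$. Take a closed ball $K\subseteq(0,2)^{n-1}$, and let $\tau_j(\lambda,\xi)$ be the point with coordinates $(1/\lambda,\xi)$. This is a tentacle. The formula holds because $\{0\}\times K$ is Zariski-dense in the smooth irreducible variety $E_j$.
\end{proof}

Next we describe $U$ by an inequality that $P$ certifies. Take a divisor $G$ supported on the boundary such that $\Oo(G)$ and $\Oo(G-Z)$ are globally generated. Let
$$y=(y_1,\ldots,y_\mu),\qquad\zeta=(\zeta_1,\ldots,\zeta_\mu),\qquad\mu>n,$$
be rational functions that generate these two sheaves, respectively. Each tuple lies in $B$ and has no common zero on $Y(\C)$. Subtracting a multiple of $\dv(h)$ from $G$, we may assume that all entries lie in $A$. The function $\omega=|\zeta|/|y|$ extends continuously to $W(\C)$, with zero set $Z(\C)$. We scale $\zeta$ so that $\omega\geq1$ on the compact set $\widehat S$. Then $h^2(\sum\zeta_i^2-\sum y_i^2)\geq0$ on $S$, and Lemma \ref{denom} yields $0\neq q\in A$ with
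\begin{equation}\label{cert}
q^2\Big(\sum_i\zeta_i^2-\sum_iy_i^2\Big)\in P.
\end{equation}
For $\ep>0$, let $\Omega_\ep=\{\omega\geq\ep\}$. This is a compact subset of $U(\C)$.

Put $\rho_0=1+|x|^2$. In local coordinates $w$ on $W(\C)$ adapted to the boundary, each of the functions $\rho_0,|y|,|\zeta|$ is the modulus of a Laurent monomial in $w$ times a positive continuous function. Since $\rho_0$ has a pole along every boundary component, $|y|^{\pm1}$ and $|\zeta|^{\pm1}$ are bounded by a multiple of a power of $\rho_0$.

\begin{lemma}\label{poly}
There is a function $\rho=C\rho_0^c\geq2$, with an integer $c\geq1$, that has the following property. Each $p\in Y(\C)$ has a neighbourhood $\Delta(p)$ which $t$ maps biholomorphically onto the polydisc of radius $1/\rho(p)$ around $t(p)$, and on which $\rho$ and $\omega$ stay between half and twice their values at $p$.
\end{lemma}
\begin{proof}
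The derivations $\partial/\partial t_i$ preserve $B$. So the gradients of $\log\rho_0$ and $\log\omega$ with respect to $t$ are bounded by $C_0\rho_0^c$, for suitable $C_0$ and $c$. Then the gradient of $\rho_0^{-c}$ is bounded by $cC_0$. Consider a path starting at $p$ whose image under $t$ has length at most $\sqrt n/(C\rho_0(p)^c)$. If $C$ is large, $\rho_0^{-c}$ changes along this path by at most half of its initial value. Consequently $\log\omega$ changes by at most $2C_0\sqrt n/C\leq\log2$. In particular, $1/h$ stays bounded when we lift a radius of the polydisc. So the polydisc misses $\{h=0\}$, and it lifts to the covering space.
\end{proof}

Let $D=2cH'$. Locally, $1/\rho$ is the modulus of an equation of $D$ times a positive continuous function. The spaces
$$F_k=H^0(U_\C,\Oo(kD))\qquad(k\in\N)$$
form a filtration of $B_\C$ with $F_kF_l\subseteq F_{k+l}$. Poles along $Z$ are not restricted. For $g\in F_k$, the function $|g|\rho^{-k}$ is continuous on $U(\C)$. An element $f\in A$ with $\deg_{\tau_j}f\leq k$ for all $j$ belongs to $F_k$.

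\begin{lemma}\label{clear}
For each $k$ there is some $\nu$ with $h^\nu F_k\subseteq A_\C$.
\end{lemma}
\begin{proof}
The function $h$ vanishes on all components of $D$ that are not components of $H$. So a fixed power of $h$ multiplies $F_k$ into $\widetilde A_\C$, where $\widetilde A=\Oo(\pi^{-1}V)\subseteq A[1/h]$. As $\pi$ is proper, $\widetilde A$ is a finite $A$-module. So another power of $h$ multiplies it into $A$.
\end{proof}

\begin{proposition}\label{point}
Assume that the tentacles of Lemma \ref{tent} do not satisfy \eqref{wide} for any constant, or that $m=0$. Let $0<\ep\leq1$ and $0\neq e\in A$. Then there are $b\in Y(\C)$ with $e(b)\neq0$, points $b_j\to b$, integers $k_j\geq1$ and $g_j\in F_{k_j}$ such that
$$|g_j|\rho^{-k_j}\leq1\text{ on }\Omega_\ep\qquad\text{and}\qquad|g_j(b_j)|^{1/k_j}\to\infty.$$
\end{proposition}
\begin{proof}
Suppose not. Consider the functions $|g|^{1/k}/\rho$, for all $k\geq1$ and all $g\in F_k$ with $|g|\rho^{-k}\leq1$ on $\Omega_\ep$. They are locally uniformly bounded on $Y(\C)\setminus\{e=0\}$. Every point of $U(\C)$ is the centre of a small coordinate polydisc whose distinguished boundary lies in this set. Indeed, choose the radii so that one monomial dominates in a local equation of the complement. If $w$ is a local equation of $D$, we can apply the maximum principle to $gw^k$. This shows that our functions are locally uniformly bounded on all of $U(\C)$. So there is a constant $C$ with
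$$\max_{\Omega_{\ep/2}}|g|\rho^{-k}\leq C^k\max_{\Omega_\ep}|g|\rho^{-k}\qquad(k\geq1,\ g\in F_k).$$

Cover $\Omega_\ep$ by finitely many small coordinate polydiscs whose closed doubles lie in $\Omega_{\ep/2}$. Suppose $g\in F_k$ vanishes to order at least $lk$ at all their centres. The Schwarz lemma for $gw^k$ gives
$$\max_{\Omega_\ep}|g|\rho^{-k}\leq(2^{-l}C')^k\max_{\Omega_\ep}|g|\rho^{-k},$$
with $C'$ independent of $g,k,l$. Fix $l$ with $2^l>C'$. Then $g$ vanishes on $S\cap Y(\R)\subseteq\Omega_\ep$, so $g=0$. Counting jets, we get
\begin{equation}\label{dim}
\dim F_k\leq C_1k^n\qquad(k\geq1).
\end{equation}

Let $f\in A$ be nonconstant. Its powers are linearly independent, so they do not all lie in $F_1$. Hence $m\geq1$ and $k:=\max_j\deg_{\tau_j}f\geq1$. Suppose $f$ has a pole of order $d\geq1$ along a component $Z'$ of $Z$. Independently of $f$, choose $a_0,\ldots,a_n\in A$ such that $a_1/a_0$ has order one along $Z'$, and $a_2/a_0,\ldots,a_n/a_0$ restrict to algebraically independent rational functions on $Z'$. Say all $a_i$ lie in $F_{c_0}$. Consider the elements
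$$f^i\,a_0^{nkd}\,(a_1/a_0)^{\beta_1}\cdots(a_n/a_0)^{\beta_n},\qquad0\leq i,\beta_1<d,\quad0\leq\beta_2,\ldots,\beta_n<kd.$$
They lie in $F_{(1+nc_0)kd}$. The order along $Z'$ determines $(i,\beta_1)$, and for fixed $(i,\beta_1)$ the leading terms along $Z'$ are linearly independent. So these $d^2(kd)^{n-1}$ real elements are linearly independent. By \eqref{dim} we get $d\leq C_1(1+nc_0)^nk$.

Thus $f\in H^0(W,\Oo(C_2kH))$ for an integer $C_2$ independent of $f$. By Serre's finiteness theorem for $\pi_*\Oo_W$, the module $\bigoplus_{l\geq0}H^0(W,\Oo(lH))$ is finite over the homogeneous coordinate ring of $\overline V$. So is its submodule $\bigoplus_{l\geq0}\big(A\cap H^0(W,\Oo(lH))\big)$. Expressing $f$ by homogeneous generators of the latter gives $\deg f\leq C_2k+C_3\leq(C_2+C_3)k$. This is \eqref{wide}, a contradiction.
\end{proof}

\section{Division with Bounded Coefficients}\label{sec:div}
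We keep the notation of the last section.

\begin{proposition}\label{bezout}
Under the assumption of Proposition \ref{point}, let $0\neq e\in A$. Then there are $b\in Y(\C)$, elements $Q,u\in A$ with $e(b)Q(b)\neq0$, positive numbers $\delta_j\to0$ and $v_{j,0},\ldots,v_{j,\ell}\in A_\C$ such that
$$Q=\delta_jv_{j,0}+\sum_{i=1}^\ell\big(x_i-x_i(b)\big)v_{j,i}$$
and
$$L(v_{j,i}v_{j,i}^*)\leq L(u)\qquad\text{for all }i,j\text{ and all }L\in P^\vee.$$
\end{proposition}

The degrees of the $v_{j,i}$ may tend to infinity. What matters is that $u$ does not depend on $j$.

\begin{proof}
Fix $\ep>0$ so small that $18\mu^2\sqrt{n+1}\,\ep\leq1$, and that $\{\omega>2\ep\}$ meets every component of $D_\C$ not contained in $Z_\C$. Take $b,b_j,k_j,g_j$ from Proposition \ref{point}, applied to $\ep$ and $eq$. Put
$$\delta_j=|b_j-b|+|g_j(b_j)|^{-1/k_j}.$$
Discarding finitely many indices, we have $b_j\in\Delta(b)$ and $0<\delta_j\leq1$.

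\medskip\noindent
\emph{Step 1: Weights.} With derivatives taken with respect to $t$, define on $Y(\C)$
$$\Gamma_j=\sup\Big\{\rho^2,\ \big|\partial^\alpha g_i/\alpha!\big|^{1/(k_i+|\alpha|)}\ \Big|\ i\leq j,\ \alpha\in\N^n\Big\},$$
where $|\alpha|=\alpha_1+\cdots+\alpha_n$. If $|g|\leq\rho^d$ on $\Delta(p)$, then Cauchy's estimate gives
\begin{equation}\label{cauchy}
|\partial^\alpha g(p)/\alpha!|\leq(2\rho(p))^d\rho(p)^{|\alpha|}\leq\rho(p)^{2d+|\alpha|}.
\end{equation}
Each $|g_i|$ is bounded on $Y(\C)$ by some $\rho^d$, so the terms with $|\alpha|\geq2d$ can be omitted from the supremum. Hence $\log\Gamma_j$ is continuous and plurisubharmonic, and $\Gamma_j$ is bounded by a power of $\rho$ that depends on $j$. Clearly $\rho^2\leq\Gamma_j\leq\Gamma_{j+1}$. If $p\in\Omega_{2\ep}\cap Y(\C)$, then $\Delta(p)\subseteq\Omega_\ep$, and \eqref{cauchy} applies to $g_i$ with $d=k_i$. Thus
\begin{equation}\label{same}
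\Gamma_j=\rho^2\qquad\text{on }\Omega_{2\ep}\cap Y(\C).
\end{equation}

We claim that there is a constant $c_1>0$ with
\begin{equation}\label{large}
\Gamma_j(p)\geq\frac{c_1}{|p-b|+\delta_j}\qquad\text{for all $j$ and all }p\in Y(\C).
\end{equation}
Outside of $\Delta(b)$ this holds because $|p-b|$ is bounded away from zero. It is also clear if $\Gamma_j(p)|p-b_j|>1/2$. In the remaining case, the path from $p$ to $b_j$ in $\Delta(b)$ that lies over a line segment stays in $\Delta(p)$. Taylor expansion at $p$ then gives
$$|g_j(b_j)|\leq\sum_\alpha\Gamma_j(p)^{k_j+|\alpha|}\big(2\Gamma_j(p)\big)^{-|\alpha|}=2^n\Gamma_j(p)^{k_j}.$$
So $\Gamma_j(p)\geq2^{-n}/\delta_j$, which proves the claim.

\medskip\noindent
\emph{Step 2: Hilbert spaces.} Choose $\kappa_0\in\N$ with $\int_{Y(\C)}|y|^{-2(n+2)}\rho^{-4\kappa_0}dt<\infty$, and put $\kappa=\kappa_0+2n+3$. For measurable $f$, set
$$\|f\|_j^2=\int_{Y(\C)}|f|^2\,|y|^{-2(n+2)}\,\Gamma_j^{-2\kappa}\,dt.$$
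These norms decrease with $j$. Let $\Hh_j$ be the space of holomorphic functions with $\|f\|_j<\infty$. The mean value inequality on $\Delta(p)$ gives $|f|\leq\rho^{d_j}\|f\|_j$ for $f\in\Hh_j$, with $d_j$ depending only on $j$. So $f$ is meromorphic on $W(\C)$, with poles bounded by $d_jD$. Hence $\Hh_j$ is a finite dimensional subspace of $B_\C$.

By \eqref{same}, the measure in this integral does not depend on $j$ on the open set $\{\omega>2\ep\}$. In adapted local coordinates on that set, its density is $|w^\alpha|^2$ times a positive continuous function, for some $\alpha\in\Z^n$. For $f\in\Hh_j$, the function $w^\alpha f$ is locally square integrable, so it extends holomorphically across the boundary. This has two consequences.
\begin{enumerate}[(a)]
\item There is some $k$ with $\Hh_j\subseteq F_k$ for all $j$. This uses the second condition on $\ep$.
\item The set $\bigcup_j\{f\in\Hh_j\mid\|f\|_j\leq1\}$ is totally bounded in $L^2(\Omega_{4\ep})$, for the common measure. This is Montel's theorem for the functions $w^\alpha f$, on finitely many charts covering $\Omega_{4\ep}$.
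\end{enumerate}

The $y_i$ generate the unit ideal of $B$. So all $\eta$ with $y_1\eta,\ldots,y_\mu\eta\in F_k$ lie in one space $F_{k'}$, where we may take $k'\geq k$. By Lemma \ref{clear}, choose $\nu$ with $h^\nu F_{k'}\subseteq A_\C$, and put $Q=qh^\nu$. Then $e(b)Q(b)\neq0$. Each $L\in P^\vee$ defines a seminorm on $F_k$ by
$$|f|_L=L(Q^2ff^*)^{1/2}.$$

\medskip\noindent
\emph{Step 3: Comparison of the norms.} The sets $\mathcal B_j=\{f\in\Hh_j\mid\|f/\omega\|_j\leq1\}$ increase with $j$. Since $\omega$ is bounded, (b) shows that their union has a finite $\ep$-net $\mathcal N$ for the norm of $L^2(\Omega_{4\ep})$. We take $\mathcal N$ inside the union, so $\mathcal N\subseteq\mathcal B_{j_0}$ for some $j_0$.

Let $j\geq j_0$ and $f\in\mathcal B_j$, and let $f_0\in\mathcal N$ be a closest element. Splitting the integral into the parts over $\Omega_{4\ep}$ and over its complement, we find
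\begin{equation}\label{net}
\|f-f_0\|_j^2\leq\ep^2+(4\ep)^2\|(f-f_0)/\omega\|_j^2\leq(9\ep)^2.
\end{equation}

Fix $L\in P^\vee$ and $j\geq j_0$. Put
$$\theta=\sup\{|f|_L\mid f\in\Hh_j,\ \|f\|_j\leq1\},\qquad\theta_0=\max_{f_0\in\mathcal N}|f_0|_L.$$
The number $\theta$ is finite, because $\dim\Hh_j<\infty$. By \eqref{net} we have $|f|_L\leq9\ep\theta+\theta_0$ for all $f\in\mathcal B_j$.

Now let $f\in\Hh_j$ with $\|f\|_j\leq1$. Theorem \ref{skoda}, with $g=y$ and $e^{-\varphi}=\Gamma_j^{-2\kappa}$, gives
$$f=\sum_iy_i\eta_i,\qquad\big\||y|\eta_i\big\|_j\leq\sqrt{n+1}.$$
So $y_l\eta_i\in\Hh_j$ for all $i,l$, and therefore $h^\nu\eta_i\in A_\C$. Since $|\zeta_l|/\omega\leq|y|$, we also have $\zeta_l\eta_i\in\sqrt{n+1}\,\mathcal B_j$. Multiply \eqref{cert} by $(h^\nu\eta_i)(h^\nu\eta_i)^*$ and apply $L$. This yields $\sum_l|y_l\eta_i|_L^2\leq\sum_l|\zeta_l\eta_i|_L^2$. Consequently
$$|f|_L\leq\sum_i|y_i\eta_i|_L\leq\sum_{i,l}|\zeta_l\eta_i|_L\leq\mu^2\sqrt{n+1}\,(9\ep\theta+\theta_0).$$
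By the choice of $\ep$ we get $\theta\leq\theta/2+\mu^2\sqrt{n+1}\,\theta_0$. With $u_0=4\mu^4(n+1)\sum_{f_0\in\mathcal N}Q^2f_0f_0^*\in A$, we have shown that
\begin{equation}\label{dom}
L(Q^2ff^*)\leq\|f\|_j^2\,L(u_0)\qquad(j\geq j_0,\ f\in\Hh_j,\ L\in P^\vee).
\end{equation}

\medskip\noindent
\emph{Step 4: Division at $b$.} Let $g=(\delta_j,\,x_1-x_1(b),\ldots,x_\ell-x_\ell(b))$. By \eqref{large} and $\Gamma_j\geq\rho^2$, there is a constant $C$, independent of $j$, with
$$(C\Gamma_j)^{-1}\leq|g|\leq C\Gamma_j.$$
Apply Theorem \ref{skoda} to $f=1$ and $e^{-\varphi}=|y|^{-2(n+2)}\Gamma_j^{-2(\kappa_0+n+2)}$. The lower bound for $|g|$ and the choice of $\kappa_0$ show that $J$ is bounded independently of $j$. We obtain
$$1=\delta_j\eta_{j,0}+\sum_{i=1}^\ell\big(x_i-x_i(b)\big)\eta_{j,i},$$
and the upper bound for $|g|$ gives $\|\eta_{j,i}\|_j^2\leq C'$ for all $i,j$. By \eqref{dom}, the elements $v_{j,i}=Q\eta_{j,i}$, $j\geq j_0$, and $u=C'u_0$ have the required properties.
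\end{proof}

\section{Characterization of Closedness}\label{sec:char}
The assumption $n\geq3$ enters through the following lemma. It is a variant of the construction in \cite{B}.

\begin{lemma}\label{curve}
Let $n\geq3$, $a\in Y(\R)$ and $b\in Y(\C)\setminus\{a\}$. Let $\mathfrak m_b\subseteq B_\C$ be the maximal ideal of $b$. There is an ideal $I\subseteq B$ with the following properties.
\begin{enumerate}[\rm(1)]
\item An element of $B$ that vanishes at all real zeros of $I$ near $a$ belongs to $I$.
\item There is some $\psi\in IB_\C\setminus I^2B_\C$ with $\mathfrak m_b\psi\subseteq I^2B_\C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take finitely many generators of the ideal of $\{a,b,\bar b\}$ in $B$. Let $\Lambda$ be the real span of these generators and of their products with the $x_i$. This linear system embeds $Y_\C\setminus\{a,b,\bar b\}$ in a projective space, and its differentials span the cotangent spaces at $a,b,\bar b$. By Bertini's theorem \cite{J}, $n-1$ general members of $\Lambda_\C$ cut out a smooth irreducible curve through these points, with a general tangent at $b$. As $\Lambda$ is Zariski-dense in $\Lambda_\C$, the members can be chosen real.

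Since $n\geq3$, we find three such curves whose tangents at $b$ are linearly independent. Let $I$ be the vanishing ideal of their union. Property (1) holds because $a$ is a smooth real point of each of the three irreducible curves.

In local coordinates centred at $b$, parametrize the curves by $\gamma_1,\gamma_2,\gamma_3$, and extend their tangents to a basis by vectors $e_4,\ldots,e_n$. The map
$$w\mapsto\gamma_1(w_1)+\gamma_2(w_2)+\gamma_3(w_3)+w_4e_4+\cdots+w_ne_n$$
defines coordinates in which the curves are the first three axes. In the completed local ring $\C[[w]]$, the ideal $I$ therefore generates
$$\widehat I=(w_1w_2,\ w_1w_3,\ w_2w_3,\ w_4,\ldots,w_n).$$
We have $w_1w_2w_3\notin\widehat I^{\,2}$, but $w_i\cdot w_1w_2w_3\in\widehat I^{\,2}$ for every $i$. Ideal quotients commute with completion, so there is some $\psi\in(I^2B_\C:\mathfrak m_b)$ outside of $I^2B_\C$. It vanishes on the curves away from $b$, hence also at $b$. So it lies in the radical ideal $IB_\C$.
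\end{proof}

\begin{theorem}\label{key}
Let $n\geq3$. Let $M\subseteq A$ be a quadratic module with at most countably many generators, such that $\Se(M)$ contains a Zariski-dense semi-algebraic set. If
$$e\cdot P^{\vv}\subseteq M\qquad\text{for some }0\neq e\in A,$$
then $S=\Se(P)$ is wide, and \eqref{wide} holds for the tentacles of Lemma \ref{tent}.
\end{theorem}
\begin{proof}
Suppose not, and take $b,Q,u,\delta_j,v_{j,i}$ from Proposition \ref{bezout}. The set $\Se(M)$ contains a nonempty open subset of $Y(\R)$, in which each generator of $M$ vanishes only on a null set. So there is a point $a\in Y(\R)\setminus\{b\}$ at which all generators are positive. Take $I$ and $\psi$ from Lemma \ref{curve}, and finitely many generators $\phi_k\in A$ of $I$. Write
$$\big(x_i-x_i(b)\big)\psi=\sum_{k,l}\alpha_{ikl}\phi_k\phi_l.$$
After multiplying $\psi$ by a power of $h$, we may assume that $\psi$ and all $\alpha_{ikl}$ lie in $A_\C$. We get the identity
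$$Q\psi=\delta_jv_{j,0}\psi+\sum_{i,k,l}(\phi_kv_{j,i})(\phi_l\alpha_{ikl})$$
in $A_\C$. Let $L\in P^\vee$. Use \eqref{CS}, and apply Proposition \ref{bezout} to the functionals $L$ and $L(\phi_k^2\,\cdot\,)$. This gives
$$|L(Q\psi)|\leq\delta_jL(u+\psi\psi^*)+L(\sigma),\qquad\sigma:=\sum_{i,k,l}\big(\phi_k^2u+\phi_l^2\alpha_{ikl}\alpha_{ikl}^*\big)\in I^2\cap A.$$
Letting $j\to\infty$, we obtain $|L(Q\psi)|\leq L(\sigma)$. So $\sigma+\chi\in P^{\vv}$ if $\chi\in A$ is the real or the imaginary part of $Q\psi$.

Modulo $I^2B_\C$ we have $eQ\psi\equiv e(b)Q(b)\psi\not\equiv0$. So for one of the two choices of $\chi$, the element $f=e(\sigma+\chi)$ lies in $I\setminus I^2$. By assumption $f\in M$. Hence $f$ is a finite sum $\sum\gamma_ig_i^2$ with $\gamma_i(a)>0$. Each $g_i$ must vanish at the real zeros of $I$ near $a$, so $g_i\in I$. Then $f\in I^2$, a contradiction.
\end{proof}

We can now prove the main result.

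\begin{theorem}\label{main}
Let $n=\dim A\geq3$, and let $S\subseteq V(\R)$ be a Zariski-dense basic closed semi-algebraic set. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $S$ is wide.
\item Every finitely generated quadratic module describing $S$ is stable, with a linear degree bound, and closed.
\item Some finitely generated preordering describing $S$ is closed.
\item Some finitely generated preordering $P$ describing $S$ satisfies $eP^{\vv}\subseteq P$ for some $0\neq e\in A$.
\item For some finitely generated preordering $P$ describing $S$, the quadratic module $P^{\vv}$ is countably generated.
\end{enumerate}
For $A=\R[X_1,\ldots,X_n]$, they are also equivalent to:
\begin{enumerate}[\rm(i)]\setcounter{enumi}{5}
\item There are tentacles $\tau_1,\ldots,\tau_m$ in $S$ and $r_1,\ldots,r_m\in\N$ with
$$r_1\deg_{\tau_1}f+\cdots+r_m\deg_{\tau_m}f\geq\deg f\qquad\text{for all }0\neq f\in A.$$
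\end{enumerate}
If these conditions hold, no finitely generated quadratic module describing $S$ has the Strong Moment Property.
\end{theorem}
\begin{proof}
Proposition \ref{suff} gives (i)$\Rightarrow$(ii). Clearly (ii) implies (iii), and (iii) implies (iv) and (v). Both of these imply (i), by Theorem \ref{key} with $M=P$ and with $M=P^{\vv}$, respectively. For the second case, note that $\Se(P^{\vv})=S$, since evaluations at points of $S$ belong to $P^\vee$. The last assertion follows from Theorem \ref{scheid}.

Now let $A$ be the polynomial ring. Obviously (vi) implies (i). Assume (iii). By Theorem \ref{key}, the tentacles of Lemma \ref{tent} satisfy \eqref{wide}. The vectors
$$\big(c\deg_{\tau_j}f-\deg f\big)_{j=1,\ldots,m}\qquad(0\neq f\in A)$$
form an additive semigroup that misses the open negative orthant. Rational convex combinations of these vectors then miss it as well, and so does the whole convex hull. Separation yields real numbers $\beta_j\geq0$ with $\sum_j\beta_j\deg_{\tau_j}\geq\deg$.

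To obtain integers, note that $|\deg_{\tau_j}f|\leq C\deg f$ for some constant $C$. The upper bound for $\deg_{\tau_j}f$ is clear. The lower bound follows by intersecting the effective divisor $\dv(f)+(\deg f)H$ with the $(n-1)$-st power of an ample divisor on $W$. So $r_j=\lceil(mC+1)\beta_j\rceil$ satisfy (vi).
\end{proof}

For sets made of standard tentacles, Netzer's original condition is thus necessary for closedness.

\begin{corollary}
Let $n\geq3$, and let the basic closed set $S\subseteq\R^n$ be the union of a bounded set and of standard tentacles in directions $z^{(1)},\ldots,z^{(m)}$, $m\geq1$. A finitely generated preordering describing $S$ is closed if and only if \eqref{netzer} holds.
\end{corollary}
\begin{proof}
If \eqref{netzer} holds, $S$ is wide. Otherwise some nonconstant polynomial is bounded on $S$, by \cite[Theorem 5.4]{N}, and $S$ is not wide.
\end{proof}

Condition (iv) allows us to drop irreducibility.

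\begin{corollary}\label{reducible}
Let $P\subseteq\R[X_1,\ldots,X_N]$ be a finitely generated preordering. Assume that no irreducible component of the Zariski closure of $\Se(P)$ has dimension one or two. Then $P$ is closed if and only if $P$ is stable and $\supp(P)$ is a radical ideal.
\end{corollary}
\begin{proof}
The ``if'' part is Theorem \ref{scheid}. Let $P$ be closed, and let $\mathfrak a$ be the vanishing ideal of $\Se(P)$, with minimal primes $\mathfrak p_i$. For $f\in\mathfrak a$, the Positivstellensatz gives $-f^{2^l}\in P$ for some $l\geq1$. Repeated use of \eqref{CS} shows $L(f)=0$ for all $L\in P^\vee$. Hence $\supp(P)=\mathfrak a$.

Let $P_i$ be the image of $P$ in $A_i=\R[\underline X]/\mathfrak p_i$. It describes a Zariski-dense set. Choose $e_i\notin\mathfrak p_i$ with $e_i\mathfrak p_i\subseteq\mathfrak a$. For $L\in P^\vee$, the functional $L(e_i^2\,\cdot\,)$ factors through $A_i$ and is nonnegative on $P_i$. As $P$ is closed, it follows that $e_i^2P_i^{\vv}\subseteq P_i$. So either $A_i=\R$, or $\Se(P_i)$ is wide by Theorem \ref{main}.

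Let $\gamma g^2$ be a term in a representation of $f\in P$, where $\gamma$ is one of the finitely many square-free products of generators. By Proposition \ref{suff}, the degree of $g$ in $A_i$ is bounded in terms of $\deg f$ whenever $\gamma\notin\mathfrak p_i$. Modulo the intersection of these $\mathfrak p_i$, we can thus replace $g$ by a polynomial of bounded degree. This changes $\gamma g^2$ by an element of $\mathfrak a$. After doing so for all terms, the total error is an element of $\mathfrak a$ of bounded degree. It has a representation of bounded degree, obtained from fixed representations of $\pm p$ for $p$ in a finite basis. So $P$ is stable.
\end{proof}

For quadratic modules that are not preorderings, we get a necessary condition.

\begin{corollary}\label{qm}
Let $n\geq3$, and let $M\subseteq A$ be a closed finitely generated quadratic module with $\Se(M)$ Zariski-dense. Then $\Se(fg)$ is wide for all nonzero $f,g\in M$. In particular, $1-p^2\in M$ holds only for constant $p$.
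\end{corollary}
\begin{proof}
For $P=\PO(fg)$ we have $fP\subseteq M$, and hence $fP^{\vv}\subseteq M^{\vv}=M$. Apply Theorem \ref{key}. For the last claim, take $f=1$ and $g=1-p^2$.
\end{proof}

\section{Examples}\label{sec:ex}
We begin with a wide set to which \eqref{netzer} does not apply. Let $S\subseteq\R^3$ be defined by $X_1\geq1$ and $|X_2^2-X_1^3|\leq X_1^2$. A standard tentacle in $S$ satisfies $3z_1\leq2z_1$, so $z_1\leq0$. But $S$ contains the tentacle
$$\tau(\lambda,\xi)=\Big(\lambda^2,\ \lambda^3\sqrt{1+\xi_1\lambda^{-2}},\ \lambda\xi_2\Big),\qquad|\xi|\leq\tfrac12.$$
The polynomials $X_1^iX_2^j(X_2^2-X_1^3)^kX_3^l$ with $j\leq1$ form a basis of $\R[\underline X]$. Their leading terms $\xi_1^k\xi_2^l\lambda^{2i+3j+4k+l}$ along $\tau$ are distinct monomials. So $\deg_\tau\geq\deg$, and $S$ is wide.

On a slab, the proof of Theorem \ref{key} becomes explicit. Put $p=X_1+X_2+X_3$ and $P=\PO((p-1)(2-p))$. Let $\phi_1,\phi_2,\phi_3$ be the monomials $X_1X_2$, $X_1X_3$, $X_2X_3$, and
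$$f=\phi_1^2+\phi_2^2+\phi_3^2-X_1X_2X_3.$$
The identity
$$pf=(p-1)\sum_k\phi_k^2+\frac12\sum_{k<l}(\phi_k-\phi_l)^2$$
shows that $f$ is a sum of squares modulo $p-c$, for each $c\in[1,2]$. The fibre theorem \cite{Sch2,CMN} states that $P^{\vv}=\bigcap_{c\in[1,2]}(P+(p-c))^{\vv}$, so $f\in P^{\vv}$. In a representation of $f$ in $P$, all squared polynomials would vanish on a segment of each coordinate axis, and hence on the three axes. Then $f$ would have order at least four at the origin. So $f\notin P$.

Wideness cannot be replaced by the absence of bounded polynomials. Mondal and Netzer \cite[Theorem 3.1]{MN} constructed a regular basic closed set $S_0\subseteq\R^2$ on which only the constants are bounded, while the polynomials of at most linear growth form an infinite dimensional space. Both properties pass to $S_0\times\R$. Polynomials of linear growth have bounded degree along each tentacle, so this set is not wide. By Theorem \ref{main}, no finitely generated preordering describing it is closed. The fibre theorem gives no information here.

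Theorem \ref{main} is false in dimension two. By Marshall's theorem \cite{M2}, the preordering $\PO(X_1(1-X_1))\subseteq\R[X_1,X_2]$ contains all polynomials that are nonnegative on the strip. So it is closed. The strip is not wide, and the preordering is not stable, by Theorem \ref{scheid}.

Finally, the preordering in (iii) cannot be replaced by a quadratic module. The term order argument of \cite[Section 6]{N} shows that $\QM(X_1-\frac12,X_2-\frac12,1-X_1X_2)$ is stable and closed, and it works equally in $\R[X_1,X_2,X_3]$. Yet $X_1$ is bounded on the corresponding set. This leaves the question whether every closed finitely generated quadratic module with Zariski-dense set is stable when $n\geq3$. We do not settle it; Corollary \ref{qm} is what our method gives in this direction.

\begin{thebibliography}{CMN}

\bibitem[An]{An} A. Andreotti: \textit{Th\'eor\`emes de d\'ependance alg\'ebrique sur les espaces complexes pseudo-concaves}, Bull. Soc. Math. France 91 (1963), 1--38.

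\bibitem[B]{B} O. Benoist: \textit{On the Bad Points of Positive Semidefinite Polynomials}, Math. Z. 300 (2022); arXiv:2103.16134.

\bibitem[CMN]{CMN} J. Cimpri\v c, M. Marshall, T. Netzer: \textit{Closures of Quadratic Modules}, Israel J. Math. 183 (2011); arXiv:0904.1468.

\bibitem[F]{F} J.-P. Ferrier: \textit{Spectral Theory and Complex Analysis}, North-Holland, Amsterdam (1973).

\bibitem[J]{J} J.-P. Jouanolou: \textit{Th\'eor\`emes de Bertini et applications}, Birkh\"auser, Boston (1983).

\bibitem[M1]{M1} M. Marshall: \textit{Positive Polynomials and Sums of Squares}, AMS Math. Surveys and Monographs 146, Providence (2008).

\bibitem[M2]{M2} M. Marshall: \textit{Polynomials Non-Negative on a Strip}, Proc. Amer. Math. Soc. 138 (2010), 1559--1567.

\bibitem[MN]{MN} P. Mondal, T. Netzer: \textit{How Fast do Polynomials Grow on Semialgebraic Sets?}, J. Algebra 413 (2014); arXiv:1305.1215.

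\bibitem[N]{N} T. Netzer: \textit{Stability of Quadratic Modules}, Manuscripta Math. 129 (2009); arXiv:0807.4403.

\bibitem[PlS1]{PlS1} D. Plaumann, C. Scheiderer: \textit{The Ring of Bounded Polynomials on a Semi-Algebraic Set}, Trans. Amer. Math. Soc. 364 (2012); arXiv:1002.1870.

\bibitem[PlS2]{PlS2} D. Plaumann, C. Scheiderer: \textit{Toric Completions and Bounded Functions on Real Algebraic Varieties}, J. London Math. Soc. 94 (2016); arXiv:1507.03034.

\bibitem[PoS]{PoS} V. Powers, C. Scheiderer: \textit{The Moment Problem for Non-Compact Semialgebraic Sets}, Adv. Geom. 1 (2001), 71--88.

\bibitem[S1]{S1} C. Scheiderer: \textit{Sums of Squares of Regular Functions on Real Algebraic Varieties}, Trans. Amer. Math. Soc. 352 (2000), 1039--1069.

\bibitem[S2]{S2} C. Scheiderer: \textit{Non-Existence of Degree Bounds for Weighted Sums of Squares Representations}, J. Complexity 21 (2005), 823--844.

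\bibitem[Sch1]{Sch1} K. Schm\"udgen: \textit{The K-Moment Problem for Compact Semi-Algebraic Sets}, Math. Ann. 289 (1991), 203--206.

\bibitem[Sch2]{Sch2} K. Schm\"udgen: \textit{On the Moment Problem of Closed Semi-Algebraic Sets}, J. reine angew. Math. 558 (2003), 225--234.

\bibitem[Si]{Si} Y.-T. Siu: \textit{Skoda's Ideal Generation from Vanishing Theorem for Semipositive Nakano Curvature and Cauchy--Schwarz Inequality for Tensors}, arXiv:1701.02404.

\bibitem[Sk]{Sk} H. Skoda: \textit{Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ecole Norm. Sup. (4) 5 (1972), 545--579.

\end{thebibliography}
\end{document}
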